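\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SI}{\textsc{SumIndex}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Labeling Schemes for Cayley Graphs and the\\ Sum-Index Barrier for Bounded Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The main evidence that distance labels for bounded degree graphs must have size $n^{1-o(1)}$ is a reduction from the Sum-Index communication problem [Kosowski, Uzna\'nski and Viennot, PODC 2019]. We show that Sum-Index has a deterministic protocol with $O(n^{4/5})$ bits, which refutes the assumption behind this evidence. It is the first polynomial saving for the problem, and it improves the bound $n/2^{\Omega(\sqrt{\log n})}$ of [Ambainis, STACS 1996]. The protocol is itself a labeling scheme. It gives adjacency and distance labels of size $O(n^{4/5})$ for circulant graphs, $O(n^{0.835})$ for Cayley graphs of abelian groups, and $n^{1-\Omega(1/\log\log n)}$ for all Cayley graphs. Finally, we obtain labels of size $n^{1-\Omega(1)}$ for the kind of shortest paths that make bounded degree graphs hard for hub labeling.
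\end{abstract}

\section{Introduction}

A labeling scheme stores a graph in its own vertices. An \emph{encoder} gives each vertex a bit string, its \emph{label}. A \emph{decoder} answers a query about two vertices from their two labels, without access to the graph. The \emph{size} of the scheme is the length of its longest label.

For graphs of bounded degree, adjacency queries are well understood. Adjiashvili and Rotbart~\cite{AR} obtained size $\log n+O(1)$ for bounded degree trees and outerplanar graphs. Alon and Nenadov~\cite{AN} reached the optimal $\frac{\Delta}{2}\log n+O(1)$ for all graphs of fixed maximum degree $\Delta$. For distance queries even the exponent of $n$ is unknown. The lower bound is $\Omega(\sqrt n)$~\cite{GPPR}, and the known upper bounds are $n^{1-o(1)}$.

Kosowski, Uzna\'nski and Viennot~\cite{KUV} traced this gap to the \emph{Sum-Index} problem. Alice and Bob both know a table $S:\Z_n\to\{0,1\}$. Alice also knows $a\in\Z_n$, and Bob knows $b\in\Z_n$. Each sends one message to a referee, who does not know $S$ and must output $S(a+b)$. Let $\SI(n)$ be the least message length of a deterministic protocol. They proved that distance labels for graphs of maximum degree $3$ need
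\begin{equation}\label{eq:kuv}
\SI(n)\big/2^{O(\sqrt{\log n})}
\end{equation}
bits. The best protocol, due to Ambainis~\cite{Amb}, sends $n^{1-o(1)}$ bits. The assumption that this is necessary makes~\eqref{eq:kuv} nearly linear. It has recently been used for approximate distances as well~\cite{KKR}.

We show that the assumption is false. A \emph{sum labeling} of a finite group $\Gamma$ assigns, for each table $S:\Gamma\to\{0,1\}$, two labels $A_S(g)$ and $B_S(g)$ to every $g\in\Gamma$. A decoder that does not depend on $S$ must compute $S(a+b)$ from $A_S(a)$ and $B_S(b)$. A Sum-Index protocol is exactly a sum labeling of $\Z_n$.

\begin{theorem}\label{thm:main}
Every abelian group of order $n$ has a sum labeling of size $O(n^{0.8343})$, with expected polynomial encoding time and decoding time $O(n^{0.44})$. The cyclic group of order $n$ has a sum labeling of size $O(n^{0.796})$. In particular, $\SI(n)=O(n^{0.796})$.
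\end{theorem}

Earlier polynomial savings need a group such as $\Z_2^t$, in which addition acts on each coordinate separately. Our scheme needs no such coordinates. It solves the problem on a small set of pairs of integer vectors, maps this set into the group by a random homomorphism, and covers all queries by translates of the image.

The reductions of~\cite{KUV,KKR} remain valid, but by Theorem~\ref{thm:main} they cannot give a bound above $n^{4/5}$. The theorem also yields short adjacency and distance labels for Cayley graphs, and labels for shortest paths in bounded degree graphs whose vertices can be addressed by sums. We do not obtain distance labels of size $n^{1-\Omega(1)}$ for \emph{all} bounded degree graphs. That question stays open, and so does the exact exponent of Sum-Index, which lies between $1/2$ and $0.796$.

Table~\ref{tab:prior} lists the earlier bounds and Table~\ref{tab:new} lists ours. Abelian groups are treated in Section~\ref{sec:abelian}, graphs in Section~\ref{sec:graphs}, and the sharper bound for cyclic groups in Appendix~\ref{apx:cyclic}. The proofs for Sections~\ref{sec:abelian} and~\ref{sec:graphs} are in Appendix~\ref{apx:proofs}.

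\begin{table}[t]
\centering
\caption{Published bounds for sum labelings of groups of order $n$.}\label{tab:prior}
\begin{tabular}{llll}
\textbf{Group} & \textbf{Upper bound} & \textbf{Lower bound} & \textbf{Ref.}\\ \hline
$\Z_2^t$ & $O(n^{0.73})$ & $\Omega(\sqrt n)$ & \cite{AL,BGKL}\\
Cyclic & $n/2^{\Omega(\sqrt{\log n})}$ & $\Omega(\sqrt n)$ & \cite{Amb,PRS}\\
Arbitrary & $O(n\log\log n/\log n)$ & $\Omega(\sqrt n)$ & \cite{PRS,BGKL}
\end{tabular}
\end{table}

\begin{table}[t]
\centering
\caption{The bounds of this paper.}\label{tab:new}
\begin{tabular}{llll}
\textbf{Group} & \textbf{Sum labeling} & \textbf{Distances in Cayley graphs} & \textbf{Ref.}\\ \hline
Cyclic & $O(n^{0.796})$ & $O(n^{4/5})$ & Thm.~\ref{thm:main}, Cor.~\ref{cor:cayley}\\
Abelian & $O(n^{0.8343})$ & $O(n^{0.835})$ & Thm.~\ref{thm:main}, Cor.~\ref{cor:cayley}\\
Arbitrary & $n^{1-\Omega(1/\log\log n)}$ & $n^{1-\Omega(1/\log\log n)}$ & Cor.~\ref{cor:groups}, Cor.~\ref{cor:cayley}
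\end{tabular}
\end{table}

\subsection{Previous Work}

Alstrup, Dahlgaard, Knudsen and Porat~\cite{ADKP} gave the first distance labels of size $o(n)$ for bounded degree graphs. Gawrychowski, Kosowski and Uzna\'nski~\cite{GKU} reduced the size to $O(n\log\log n/\log n)$. Both are \emph{hub labelings}: each vertex stores its distances to a set of hubs, and any two vertices share a hub on a shortest path between them. Hub labelings of bounded degree graphs need $n/2^{O(\sqrt{\log n})}$ hubs per vertex in the worst case~\cite{KUV}. That bound is unconditional and is not affected by our result.

Sum-Index is also known as the shift function and as the generalized addressing function. It was first studied because a nearly linear lower bound would imply circuit lower bounds. Pudl\'ak, R\"odl and Sgall~\cite{PRS} found a protocol with $O(n\log\log n/\log n)$ bits, which uses only that $b\mapsto a+b$ is a permutation. Ambainis~\cite{Amb} improved it for cyclic groups. For $\Z_2^t$, Babai, Kimmel and Lokam obtained $O(n^{0.92})$, and Ambainis and Lokam~\cite{AL} obtained $O(n^{0.73})$; see the joint account in~\cite{BGKL}.

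We use three known ideas. The first, from~\cite{BGKL}, is that each monomial of $P(x+y)$ has at most half of the degree of $P$ in $x$ or in $y$. The second, from~\cite{AL}, is to restrict the sum to a set of low weight and to cover the group by translates of that set. The third is to hash integer vectors with prescribed frequencies into a group, as Coppersmith and Winograd~\cite{CW} do for matrix multiplication; see also~\cite{KSS}. The new step is to restrict the two summands together with their sum, and to translate the two summands independently. This is what transfers the polynomial method to groups that have no suitable coordinates.

\subsection{Preliminaries}

Logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. We write $H$ both for the binary entropy function and for the entropy of a random variable. For $0\le j\le m/2$ we use the standard estimates
\begin{equation}\label{eq:binom}
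\frac{2^{mH(j/m)}}{m+1}\le\binom mj\le\sum_{i\le j}\binom mi\le 2^{mH(j/m)}.
\end{equation}
The indicator vector of a set $X$ is $\mathbf 1_X$.

Abelian groups are written additively. In other groups, a sum labeling must return $S(ab)$. Let $C\subseteq\Gamma\setminus\{1\}$ be closed under inverses. The \emph{Cayley graph} of $(\Gamma,C)$ has vertex set $\Gamma$, and $u,v$ are adjacent when $u^{-1}v\in C$. It is \emph{circulant} if $\Gamma$ is cyclic.

Every label starts with a header of $O(\log n)$ bits that gives $n$ and the lengths of its fields. Running times refer to a RAM with words of $\Theta(\log n)$ bits. The encoder receives the group by its table of operations.

\section{An $O(n^{0.8343})$ Sum Labeling for Abelian Groups}\label{sec:abelian}

This section describes one scheme that works in every abelian group. Its decoder does not need to know the group.

\subsection{Our Methods}

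Suppose that we have two sets of about $n$ integer vectors each, and that every vector of the first set has $D$ designated partners in the second. A random homomorphism places both sets in $\Gamma$ with few collisions. The designated pairs then make up a fraction of about $D/n$ of all queries $(a,b)$. Hence about $n/D$ random translates of them cover every query, up to a logarithmic factor.

Each label has one block for each translate. If a block simply listed the answers for all $D$ partners, the label would have about $n$ bits. We choose the vectors so that $D$ is polynomial in $n$ and a block needs only $D^{1-\Omega(1)}$ bits.

\subsection{A Compact Pattern of Nested Sets}

\begin{definition}\label{def:pattern}
A \emph{pattern} in $\Z^T$ consists of finite sets $\cX,\cY\subset\Z^T$ and a nonempty set $\cP\subseteq\cX\times\cY$. It has \emph{cost} at most $c$ if, for every $f:\Z^T\to\{0,1\}$, there are strings $A_f(x)$ for $x\in\cX$ and $B_f(y)$ for $y\in\cY$, of at most $c$ bits each, with the following property. For all $(x,y)\in\cP$, the value $f(x+y)$ is computed from $x$, $y$, $A_f(x)$ and $B_f(y)$ by a rule that does not depend on $f$.

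The pattern is \emph{$n$-separated} if, for any two distinct vectors of $\cX$ and for any two distinct vectors of $\cY$, some coordinate of their difference is coprime to $n$.
\end{definition}

For $k\ge1$, the \emph{nested pattern} $\Pi_k$ in $\Z^{5k}$ is given by
\[
\cX=\{\mathbf 1_X:|X|=3k\},\qquad \cY=\{-\mathbf 1_Y:|Y|=2k\},\qquad \cP=\{(\mathbf 1_X,-\mathbf 1_Y):Y\subset X\},
\]
where $X,Y\subseteq[5k]$. Thus $|\cX|=|\cY|=\binom{5k}{2k}$ and $|\cP|=\binom{5k}{2k}\binom{3k}{k}$. The difference of two distinct vectors on the same side has a coordinate $\pm1$, so $\Pi_k$ is $n$-separated for every $n$.

The sum of a pair in $\cP$ is the indicator vector of the $k$-element set $X\setminus Y$. Write $f(U)$ for $f(\mathbf 1_U)$, let $U$ range over the $k$-element subsets of $[5k]$, and put $h=\lfloor k/2\rfloor$. The two strings consist of the following sums modulo $2$:
\begin{align*}
\alpha_I&=\sum_{U:\ I\subseteq U\subseteq X}f(U) &&\text{for } I\subseteq X,\ |I|\le h,\\
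\beta_J&=\sum_{U:\ U\setminus Y=J}f(U) &&\text{for } J\subseteq[5k]\setminus Y,\ |J|<k-h.
\end{align*}
The bits $\alpha_I$ depend only on $f$ and $X$. The bits $\beta_J$ depend only on $f$ and $Y$.

\begin{lemma}\label{lem:nested}
If $Y\subset X$, then
\begin{equation}\label{eq:decode}
f(X\setminus Y)\equiv\sum_{\substack{I\subseteq Y\\ |I|\le h}}\alpha_I+\sum_{\substack{J\subseteq X\setminus Y\\ |J|<k-h}}\binom{k-|J|-1}{h}\beta_J\pmod 2.
\end{equation}
Consequently $\Pi_k$ has cost at most $2^{3kH(1/6)}$.
\end{lemma}

The first sum in~\eqref{eq:decode} is an inclusion--exclusion formula stopped halfway, and the second sum cancels its error. The cost should be compared with the number of partners of a vector, which is about $2^{3kH(1/3)}$.

\subsection{Warm-Up: an $O(n^{0.97})$ Sum Labeling of $\Z_n$}

A weaker polynomial saving follows by a direct reduction to $\Z_2^t$. Let $t=\lceil\log_{32}n\rceil$ and write $a,b\in\{0,\dots,n-1\}$ in base $32$. Split the digits as $a_i=2a_i'+x_i$ and $b_i=2b_i'+y_i$ with $x_i,y_i\in\{0,1\}$. Then
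\[
a+b=\sum_{i=0}^{t-1}32^i\bigl(2w_i+(x_i\oplus y_i)\bigr),\qquad\text{where } w_i=a_i'+b_i'+x_iy_i.
\]
For each vector $w$, define a table on $\Z_2^t$ by $S_w(z)=S(\sum_i32^i(2w_i+z_i)\bmod n)$. The required bit is $S_w(x\oplus y)$.

Alice does not know $w$, but she knows that $a_i'\le w_i\le a_i'+16$. She sends $a$ and, for each of the $17^t$ candidates $w$, her message for $S_w$ in the protocol of~\cite{AL}. Bob does the same. The referee computes $w$ and reads the matching pair of messages. The length is $O(17^t\,2^{0.73t})=O(n^{0.97})$.

This protocol uses only one bit in every five. The encoder below dispenses with digits altogether.

\subsection{The Encoder}

Fix an abelian group $\Gamma$ of order $n$ and an $n$-separated pattern with $|\cX|,|\cY|\le n/4$.

\subsubsection{Covering the Queries.}

\begin{lemma}\label{lem:cover}
Let $R=\lceil12n^2\ln n/|\cP|\rceil$. There are a homomorphism $\phi:\Z^T\to\Gamma$, sets $\cX'\subseteq\cX$ and $\cY'\subseteq\cY$, and pairs $(r_1,s_1),\dots,(r_R,s_R)\in\Gamma^2$ such that:
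\begin{enumerate}
\item $\phi$ is injective on $\cX'$ and on $\cY'$;
\item for all $a,b\in\Gamma$ there are $j\in[R]$ and $(x,y)\in\cP\cap(\cX'\times\cY')$ with $a=r_j+\phi(x)$ and $b=s_j+\phi(y)$.
\end{enumerate}
\end{lemma}

\subsubsection{The Final Labels.}

Given the table $S$, define for every $j\in[R]$ the function
\[
f_j(z)=S\bigl(r_j+s_j+\phi(z)\bigr),\qquad z\in\Z^T.
\]
The label $A_S(a)$ has $R$ blocks of equal length. By the first part of Lemma~\ref{lem:cover}, at most one $x\in\cX'$ satisfies $a=r_j+\phi(x)$. If there is one, block $j$ holds the bit $1$, the vector $x$, and the string $A_{f_j}(x)$. Otherwise the block is all zeros. The label $B_S(b)$ is built in the same way from the vectors $y\in\cY'$ with $b=s_j+\phi(y)$ and the strings $B_{f_j}(y)$.

\subsection{Decoding}

The decoder looks for an index $j$ such that both $j$-th blocks are nonzero and their vectors form a pair $(x,y)\in\cP$. Lemma~\ref{lem:cover} guarantees that such an index exists. For any such index, the decoding rule of the pattern returns
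\[
f_j(x+y)=S\bigl(r_j+\phi(x)+s_j+\phi(y)\bigr)=S(a+b).
\]
The decoder uses the pattern, but not $\Gamma$, $\phi$ or the translates.

A vector is stored by its index in $\cX$ or $\cY$, in $O(\log n)$ bits. Counting the bits in the $R$ blocks gives the following lemma.

\begin{lemma}\label{lem:transfer}
Suppose that an $n$-separated pattern has cost at most $c$ and that $|\cX|,|\cY|\le n/4$. Then every abelian group of order $n$ has a sum labeling of size
\[
O\!\left(\frac{n^2\log n}{|\cP|}\,(c+\log n)\right).
\]
\end{lemma}

We apply it to $\Pi_k$, where $k$ is the largest integer with $\binom{5k}{2k}\le n/4$. If $n<40$ there is no such $k\ge1$, and the labels hold the whole table.

\begin{lemma}\label{lem:size}
For this choice the labels have size $O(n^{1-\eta}\log^2n)$, where
\[
\eta=\frac{\frac52\log(5/4)}{\log(3125/108)}=0.16577\ldots,
\]
and they can be decoded in time $O(n^{0.44})$.
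\end{lemma}

\subsection{Computing the Embedding $\phi$}

The proof of Lemma~\ref{lem:cover} chooses $\phi$ and then the translates at random. Each of the two choices succeeds with probability at least $1/3$. Success can be checked in polynomial time, since $\cP$ has at most $n^2$ elements. Each bit $\alpha_I$ or $\beta_J$ is a sum of at most $\binom{5k}{k}\le n$ table entries. The encoder therefore runs in expected polynomial time, and the labels it outputs are always correct. With Lemma~\ref{lem:size}, this proves the first statement of Theorem~\ref{thm:main}.

\subsection{Improvements and Special Cases}

In a cyclic group the vectors of a pattern need not be binary. Appendix~\ref{apx:cyclic} uses this freedom to reach size $O(n^{0.796})$, which completes the proof of Theorem~\ref{thm:main}.

A group that is not abelian inherits the saving of its largest abelian section.

\begin{lemma}\label{lem:section}
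Let $\Gamma$ be a group of order $n$, let $\Lambda$ be a subgroup, and let $K$ be a normal subgroup of $\Lambda$ such that $\Lambda/K$ is abelian of order $m$. Then $\Gamma$ has a sum labeling of size $O(n\,m^{-0.165})$.
\end{lemma}

Sabatini~\cite{Sab} proved that, for an absolute constant $c_0>0$, every group of order $n\ge3$ has a nilpotent subgroup $N$ of class at most $2$ and order at least $n^{c_0/\log\log n}$. Both $[N,N]$ and $N/[N,N]$ are abelian, and one of them has order at least $\sqrt{|N|}$. Lemma~\ref{lem:section} now gives the following.

\begin{corollary}\label{cor:groups}
Every group of order $n$ has a sum labeling of size $n^{1-\Omega(1/\log\log n)}$.
\end{corollary}

\section{Labeling Schemes for Cayley Graphs and Bounded Degree Graphs}\label{sec:graphs}

In a Cayley graph the distance from $u$ to $v$ depends only on $u^{-1}v$, so sum labelings apply directly. The degree is arbitrary.

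\begin{corollary}\label{cor:cayley}
There are distance labeling schemes, and hence adjacency labeling schemes, of size
\begin{enumerate}
\item $O(n^{4/5})$ for the circulant graphs on $n$ vertices;
\item $O(n^{0.835})$ for the Cayley graphs of abelian groups of order $n$;
\item $n^{1-\Omega(1/\log\log n)}$ for all Cayley graphs on $n$ vertices.
\end{enumerate}
\end{corollary}

By the correspondence of Kannan, Naor and Rudich~\cite{KNR}, one graph with $2^{O(n^{4/5})}$ vertices contains every $n$-vertex circulant graph as an induced subgraph. The exponent cannot go below $1/2$. Indeed, placing its vertices on a Sidon set embeds any graph on $\Theta(\sqrt n)$ vertices in an $n$-vertex circulant graph as an induced subgraph~\cite{BS}, and the lower bound of Moon~\cite{Moon} for general graphs applies.

We return to graphs of bounded degree. In a hub labeling, the vertex through which a query is answered is stored by both endpoints. Theorem~\ref{thm:main} lets the decoder read data at a vertex that is determined only by the two endpoints together.

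\begin{definition}
Let $G=(V,E)$ be a graph and $\Gamma$ an abelian group. A \emph{$(p,\mu)$-guide} consists of a map $\nu:V\to\Gamma$ that takes each value at most $\mu$ times, and of maps $\sigma_i,\tau_i:V\to\Gamma$ for $i\in[p]$. A pair $(u,v)$ is \emph{guided} if some shortest path from $u$ to $v$ uses only vertices $w$ with
\[
\nu(w)\in\{\sigma_i(u)+\tau_i(v):i\in[p]\}.
\]
\end{definition}

\begin{theorem}\label{thm:guided}
An $n$-vertex graph with maximum degree $\Delta\geq1$ and a $(p,\mu)$-guide in $\Gamma$ has labels of size $O(p\,\mu\,\Delta\,|\Gamma|^{0.835}\log n)$ from which the decoder computes an upper bound on the distance of every pair. The bound is exact for all guided pairs. The decoder needs no knowledge of the graph or of the guide.
\end{theorem}

\begin{remark}
The graphs behind~\eqref{eq:kuv} and behind the hub lower bound of~\cite{KUV} have $O(\sqrt{\log n})$ layers, each indexed by a box $\{0,\dots,s-1\}^\ell$. The hard pairs are vertices $x,z$ of the two outer layers whose shortest path passes through $(x+z)/2$. In each layer, the path agrees with $x$, $z$ or $(x+z)/2$ in prescribed coordinates. Name a vector $y$ by $2y\in\Z_{2s}^\ell$, and give each auxiliary vertex the name of a layer vertex to which it is attached. These pairs are then guided with $p,\mu=n^{o(1)}$. So they have labels of size $n^{0.835+o(1)}$ in every subgraph in which their paths survive, whereas hub labels for them need size $n^{1-o(1)}$ in the full graph.
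\end{remark}

\appendix

\section{Missing Proofs from Sections~\ref{sec:abelian} and~\ref{sec:graphs}}\label{apx:proofs}

\subsection{Proof of Lemma~\ref{lem:nested}}

We compute the coefficient of each $f(U)$ on the right side of~\eqref{eq:decode}. Only sets $U\subseteq X$ occur. For the first sum this holds by the definition of $\alpha_I$. For the second it holds because $U\setminus Y\subseteq X$ and $Y\subset X$.

Fix $U\subseteq X$ with $|U|=k$ and let $m=|U\cap Y|$. The first sum contains $f(U)$ once for each $I\subseteq U\cap Y$ with $|I|\le h$, that is, $\sum_{i\le h}\binom mi$ times. In the second sum $f(U)$ can occur only for $J=U\setminus Y$, which has size $k-m$. This term is present exactly when $m>h$, and its coefficient is then $\binom{m-1}{h}$.

If $m=0$, then $U=X\setminus Y$ and the total coefficient is $1$. If $m\ge1$, then
\[
\sum_{i\le h}\binom mi\equiv\sum_{i\le h}(-1)^i\binom mi=(-1)^h\binom{m-1}{h}\pmod 2.
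\]
For $m\le h$ this is $0$, and for $m>h$ it is cancelled by the second sum. This proves~\eqref{eq:decode}.

Both $X$ and $[5k]\setminus Y$ have $3k$ elements, and $k-h-1\le h\le k/2$. By~\eqref{eq:binom}, each string has at most $\sum_{i\le h}\binom{3k}{i}\le2^{3kH(1/6)}$ bits. \qed

\subsection{Proof of Lemma~\ref{lem:cover}}

Choose $g_1,\dots,g_T\in\Gamma$ independently and uniformly, and set $\phi(z)=\sum_iz_ig_i$. Multiplication by an integer coprime to $n$ permutes $\Gamma$. Since the pattern is $n$-separated, $\phi(x-x')$ is therefore uniform in $\Gamma$ for distinct $x,x'\in\cX$.

Let $\cX'$ consist of the vectors of $\cX$ whose image is shared with no other vector of $\cX$, and define $\cY'$ likewise. The first property holds by definition. A given $x\in\cX$ lies outside $\cX'$ with probability at most $|\cX|/n\le1/4$, and the same holds for $\cY$. So the expected number of pairs of $\cP$ outside $\cP'=\cP\cap(\cX'\times\cY')$ is at most $|\cP|/2$. By Markov's inequality, $|\cP'|\ge|\cP|/4$ with probability at least $1/3$. Fix such a $\phi$.

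Now choose the pairs $(r_j,s_j)$ independently and uniformly from $\Gamma^2$, and fix $a,b\in\Gamma$. The pair $(a-r_j,b-s_j)$ is uniform in $\Gamma^2$. The map $(x,y)\mapsto(\phi(x),\phi(y))$ is injective on $\cP'$, so this pair lies in the image of $\cP'$ with probability $|\cP'|/n^2$. The probability that this happens for no $j$ is at most
\[
\exp\bigl(-R|\cP|/(4n^2)\bigr)\le n^{-3}.
\]
By a union bound over $(a,b)$, the second property holds with probability at least $1-1/n$. \qed

\subsection{Proof of Lemma~\ref{lem:size}}

The ratio $\binom{5k+5}{2k+2}/\binom{5k}{2k}$ is bounded by a constant. The maximality of $k$ thus gives $\binom{5k}{2k}=\Theta(n)$ and $k=\Theta(\log n)$. We have
\[
5H(2/5)=\log\tfrac{3125}{108},\qquad 3H(1/3)=\log\tfrac{27}{4},\qquad 3H(1/3)-3H(1/6)=\tfrac52\log\tfrac54.
\]
By~\eqref{eq:binom}, the quantity $2^{5kH(2/5)}$ is $\Omega(n)$ and $O(n\log n)$, and $|\cP|=\Omega(n\,2^{3kH(1/3)}/\log n)$. Lemma~\ref{lem:nested} allows $c=2^{3kH(1/6)}$, which is $\Omega(\log n)$. Lemma~\ref{lem:transfer} then bounds the size by
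\[
O\bigl(n\log^2n\cdot2^{-3k(H(1/3)-H(1/6))}\bigr)=O(n^{1-\eta}\log^2n).
\]

The same estimates give $R=O(n\log^2n\cdot2^{-3kH(1/3)})=O(n^{0.433})$ and $c=O(n^{0.402})$. For this pattern we store $X$ and $Y$ as strings of $5k=O(\log n)$ bits, and we list the sets $I$ and $J$ in a fixed order. The decoder tests $Y\subset X$ in each of the $R$ pairs of blocks. It then scans one pair of blocks to evaluate~\eqref{eq:decode}. This takes time $(R+c)\log^{O(1)}n=O(n^{0.44})$. \qed

\subsection{Proof of Lemma~\ref{lem:section}}

Fix a set $L$ of left coset representatives and a set $L'$ of right coset representatives of $\Lambda$ in $\Gamma$. Let $\pi:\Lambda\to\Lambda/K$ be the quotient map, and fix $\psi:\Lambda/K\to\Lambda$ with $\pi\circ\psi$ the identity. For $g\in L$, $\kappa\in K$ and $g'\in L'$, define a table on $\Lambda/K$ by
\[
S_{g,\kappa,g'}(z)=S\bigl(g\,\kappa\,\psi(z)\,g'\bigr).
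\]
Write $a=g\lambda$ and $b=\lambda'g'$ with $g\in L$, $g'\in L'$ and $\lambda,\lambda'\in\Lambda$. There is a unique $\kappa\in K$ with $\lambda\lambda'=\kappa\,\psi(\pi(\lambda)+\pi(\lambda'))$. For this $\kappa$,
\[
S(ab)=S_{g,\kappa,g'}\bigl(\pi(\lambda)+\pi(\lambda')\bigr).
\]

The label $A_S(a)$ holds $a$ and, for every choice of $(\kappa,g')$, the $A$-label of $\pi(\lambda)$ for the table $S_{g,\kappa,g'}$. The label $B_S(b)$ holds $b$ and, for every choice of $(g,\kappa)$, the $B$-label of $\pi(\lambda')$. From $a$ and $b$ the decoder computes $(g,\kappa,g')$ and decodes the corresponding pair of labels. Each side stores $|K|\,|\Gamma|/|\Lambda|=n/m$ labels, each of size $O(m^{0.8343})$. \qed

\subsection{Proof of Corollary~\ref{cor:cayley}}

The distance from $u$ to $v$ equals the distance from the identity to $u^{-1}v$. It lies in $\{0,\dots,n-1,\infty\}$, so its bits form $\lceil\log(n+1)\rceil$ tables on $\Gamma$. For each of these tables $S$, the vertex $u$ stores $A_S(u^{-1})$ and $B_S(u)$. The extra factor $O(\log n)$ is absorbed by the stated exponents.

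In the first two cases the decoder depends only on $n$. In the third case it depends on $\Gamma$. There are $n^{O(\log^2n)}$ groups of order $n$ up to isomorphism~\cite{Pyb}, so $O(\log^3n)$ further bits identify the group. \qed

\subsection{Proof of Theorem~\ref{thm:guided}}

Number the vertices. For $\gamma\in\Gamma$, the \emph{record} of $\gamma$ lists the vertices $w$ with $\nu(w)=\gamma$, together with their neighbors. Pad all records to a common length of $O(\mu\Delta\log n)$ bits. Each bit position then defines a table $S$ on $\Gamma$.

The vertex $u$ stores its number and, for each such table $S$ and each $i\in[p]$, the labels $A_S(\sigma_i(u))$ and $B_S(\tau_i(u))$. From the labels of $u$ and $v$, the decoder recovers the records of the $p$ elements $\sigma_i(u)+\tau_i(v)$. It returns the distance from $u$ to $v$ in the graph formed by the edges in these records, or $\infty$ if there is no path. This graph is a subgraph of $G$, and it contains a shortest path from $u$ to $v$ when $(u,v)$ is guided. \qed

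\section{Sum Labelings for Cyclic Groups}\label{apx:cyclic}

We prove the second statement of Theorem~\ref{thm:main} by applying Lemma~\ref{lem:transfer} to a different pattern.

It suffices to treat groups of prime order. Given $n$, choose a prime $N$ with $2n\le N\le4n$. Regard $a$ and $b$ as integers in $\{0,\dots,n-1\}$, and use the table $S'(z)=S(z\bmod n)$ on $\{0,\dots,N-1\}$. Since $a+b<N$, a sum labeling of $\Z_N$ for $S'$ returns $S(a+b)$.

List the integers as $z_0,z_1,z_2,\ldots=0,1,-1,2,-2,\ldots$ and define the \emph{rank} by $\rho(z_j)=j$. For a vector $u$, let $\rho(u)=\sum_i\rho(u_i)$. The next lemma is the degree-splitting argument of~\cite{BGKL,AL}, with integer interpolation nodes.

\begin{lemma}\label{lem:poly}
Let $d\ge1$ be an integer. A pattern in $\Z^T$ with $\rho(x+y)\le d$ for all $(x,y)\in\cP$ has cost $O\bigl(\binom{T+\lfloor d/2\rfloor}{T}\log(d+1)\bigr)$.
\end{lemma}

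\begin{proof}
Take a prime $q$ with $d<q\le2d$. The nodes $z_0,\dots,z_d$ form an interval of integers, so they are distinct in $\mathbb F_q$. Let $D=\{u\in\Z^T:\rho(u)\le d\}$. For $u\in D$, the polynomial
\[
Q_u(w)=\prod_{i=1}^T\ \prod_{j<\rho(u_i)}(w_i-z_j)
\]
has degree $\rho(u)$. For $w\in D$, the value $Q_u(w)$ is nonzero in $\mathbb F_q$ exactly when $\rho(w_i)\ge\rho(u_i)$ for all $i$. If $D$ is sorted by rank, the matrix $(Q_u(w))_{u,w\in D}$ is therefore triangular with a nonzero diagonal. So every $f:\Z^T\to\{0,1\}$ agrees on $D$ with a polynomial $P$ over $\mathbb F_q$ of degree at most $d$.

Expand $P(x+y)=\sum_{|e|+|e'|\le d}c_{e,e'}\,x^ey^{e'}$, where $e$ and $e'$ are exponent vectors and $|\cdot|$ is the total degree. The string $A_f(x)$ lists the value $\sum_ec_{e,e'}x^e$ for every $e'$ with $|e'|\le d/2$. The string $B_f(y)$ lists the value $\sum_{|e'|>d/2}c_{e,e'}y^{e'}$ for every $e$ with $|e|<d/2$. The decoder multiplies these values by $y^{e'}$ and $x^e$ respectively, and adds them. Every term of the expansion is counted once, so the result is $P(x+y)=f(x+y)$. Each list has at most $\binom{T+\lfloor d/2\rfloor}{T}$ field elements.
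\end{proof}

Define $G(\theta)=(1+\theta)\log(1+\theta)-\theta\log\theta$ for $\theta>0$. This function is continuous and increasing, and $\binom{T+m}{T}\le2^{T\,G(m/T)}$ for $m\geq1$.

\begin{lemma}\label{lem:types}
Let $(\xi,\zeta)$ be a fixed pair of integer random variables with finite support and rational probabilities. Suppose that $H_0=\max\{H(\xi),H(\zeta)\}$ and $\lambda=\E\,\rho(\xi+\zeta)$ are positive. For every prime $N$, the group $\Z_N$ has a sum labeling of size $O(N^{\omega}\log^{O(1)}N)$, where
\[
\omega=2-\frac{H(\xi,\zeta)-G(\lambda/2)}{H_0}.
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $T$ be the largest multiple of the common denominator of the probabilities with $2^{TH_0}\le N/4$. Then $2^{TH_0}=\Theta(N)$. Let $\cP$ consist of the pairs $(x,y)\in\Z^T\times\Z^T$ in which each value $(i,j)$ occurs in exactly $T\Pr[\xi=i,\zeta=j]$ coordinates. Let $\cX$ and $\cY$ be the two projections of $\cP$. The usual bounds on multinomial coefficients give
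\[
|\cX|,|\cY|\le2^{TH_0}\le N/4,\qquad |\cP|\ge2^{TH(\xi,\zeta)}/T^{O(1)}.
\]
All coordinates are bounded by a constant and $N$ is a large prime, so the pattern is $N$-separated. Every pair in $\cP$ has $\rho(x+y)=\lambda T$. By Lemma~\ref{lem:poly} the cost is $O(2^{T\,G(\lambda/2)}\log T)$. The claim follows from Lemma~\ref{lem:transfer}.
\end{proof}

It remains to choose the distribution. We make the rank of the sum geometric, and we split the sum into two halves perturbed by a discrete Gaussian.

\begin{lemma}\label{lem:dist}
There is a pair $(\xi,\zeta)$ as in Lemma~\ref{lem:types} with
\[
H(\xi,\zeta)>4.207,\qquad H_0<2.348,\qquad G(\lambda/2)<1.378.
\]
\end{lemma}

\begin{proof}
We first construct a pair with infinite support. Let $\Pr[U=z_j]=2^{-j-1}$ for $j\ge0$. Thus $\Pr[U=m]=4^{-m}$ for $m\ge1$, and $\Pr[U=-m]=4^{-m}/2$ for $m\ge0$. Summing the series gives
\[
H(U)=2,\qquad \E\,\rho(U)=1,\qquad \E\,U=\tfrac29,\qquad \E\,U^2=\tfrac{10}{9},\qquad \operatorname{Var}U=\tfrac{86}{81}.
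\]
Given $U$, draw $W$ from $\Z+U/2$ with probability proportional to $\exp(-W^2/(2v))$, where $v=5/4$. Set
\[
\xi=U/2+W,\qquad \zeta=U/2-W.
\]
Both are integers. The conditional law of $W$ is symmetric about $0$, so $\xi$ and $\zeta$ have the same law. Since $\xi+\zeta=U$, we have $\lambda=1$ and $G(\lambda/2)=\frac32\log3-1=1.3774\ldots$.

By Poisson summation, for $s>0$ and real $\theta$,
\[
Z(s,\theta):=\sum_{m\in\Z}e^{-(m+\theta)^2/(2s)}=\sqrt{2\pi s}\,\Bigl(1+2\sum_{j\ge1}e^{-2\pi^2sj^2}\cos2\pi j\theta\Bigr).
\]
For $s\ge5/4$ we have $e^{-2\pi^2s}<2\cdot10^{-11}$, so the bracket is within $10^{-9}$ of $1$. The conditional second moment of $W$ is $2s^2\,\partial_s\ln Z(s,U/2)$ at $s=v$. Differentiating the series shows that it is within $10^{-7}$ of $v$. The conditional entropy of $W$ equals $\log Z(v,U/2)+\frac{\log e}{2v}\E[W^2\mid U]$. Hence
\[
H(\xi,\zeta)=H(U)+H(W\mid U)\ge2+\tfrac12\log(2\pi ev)-10^{-6}>4.208.
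\]

Next, $\E\,\xi=1/9$ and $\operatorname{Var}\xi=\frac14\operatorname{Var}U+\E\,W^2<s_0$, where $s_0=1.5155$. Apply Gibbs' inequality with the reference law proportional to $\exp(-(m-1/9)^2/(2s_0))$ on $\Z$. This gives
\[
H(\xi)\le\log Z(s_0,-1/9)+\frac{\log e}{2s_0}\operatorname{Var}\xi\le\tfrac12\log(2\pi es_0)+10^{-6}<2.3471.
\]

The probabilities of $(\xi,\zeta)$ decay exponentially. Conditioning on a large box and rounding the probabilities to rationals therefore changes the three entropies and $\lambda$ by arbitrarily small amounts. All three inequalities in the statement are strict, so they are preserved.
\end{proof}

For this pair, Lemma~\ref{lem:types} gives
\[
\omega<2-\frac{4.207-1.378}{2.348}<0.7952.
\]
Thus $\Z_n$ has a sum labeling of size $O(n^{0.796})$ for every $n$, which completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
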